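\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
{\renewcommand\theinnercustomthm{#1}\innercustomthm}
{\endinnercustomthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CO}{\mathcal O}
\newcommand{\CW}{\mathcal W}
\newcommand{\GU}{\CG^{(0)}}
\newcommand{\supp}{\operatorname{supp}}

\title[Purely infinite groupoids and dimension]{Purely infinite \'{e}tale groupoids, their $C^*$-algebras and the dimension of the unit space}
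\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37B05, 46L35, 54F45}
\keywords{Purely infinite groupoids, Strong pure infiniteness, Weakly infinite-dimensional spaces, Euler class}

\begin{document}

\begin{abstract}
Ma proved that a purely infinite locally compact Hausdorff \'{e}tale groupoid has a purely infinite reduced $C^*$-algebra if the functions on its unit space separate ideals and all open sets of units are groupoid small. In this paper, we show that the smallness hypothesis can be replaced by the mild freeness condition that it implies, with strong pure infiniteness as the conclusion, whenever the unit space is finite-dimensional or, more generally, weakly infinite-dimensional. We then show that the restriction on the dimension cannot be removed, even for free actions of a locally finite abelian group. This also yields a nuclear locally purely infinite $C^*$-algebra which is not weakly purely infinite. In addition, we prove Ma's conjecture on weakly purely infinite groupoids.
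\end{abstract}
\maketitle

\section{Introduction}
Paradoxical decompositions in a dynamical system are expected to make its $C^*$-algebra purely infinite. For simple $C^*$-algebras, results of this kind go back to Anantharaman-Delaroche \cite{A-D} and Laca--Spielberg \cite{L-S}. For non-simple $C^*$-algebras, Kirchberg and R{\o}rdam introduced pure infiniteness in \cite{K-Rord} and its weak and strong forms in \cite{Kir-Rord}. The strong form is the one used in classification, because it amounts to $\CO_\infty$-absorption in the separable nuclear case. A recent preprint of OpenAI \cite{OAI} shows that pure infiniteness implies the strong form, and that the weak form does so for exact algebras. To apply these results to a groupoid $C^*$-algebra $C^*_r(\CG)$, however, one has to control all of its positive elements, while the dynamics only provides information on functions on the unit space $\GU$.

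This gap has mostly been bridged by using projections. R{\o}rdam and Sierakowski \cite{R-S} treated actions on totally disconnected spaces, B\"{o}nicke--Li \cite{B-L} and Rainone--Sims \cite{Ra-Sims} treated ample groupoids, and Brown--Clark--Sierakowski \cite{B-C-S} treated minimal groupoids. The most general results in this direction that we know are due to Kwa\'{s}niewski--Meyer \cite{K-M} and Kwa\'{s}niewski--Meyer--Prasad \cite[Theorem 6.1]{K-M-P}. They require that there be finitely many invariant open sets, or that compact open sets separate them, and the resulting algebras always have the ideal property. Criteria that need no projections have relied on an additional dynamical hypothesis, such as the $G$-separating condition of Kirchberg and Sierakowski \cite{Kir-S2} or the uniform tower property in \cite{M2}. For groupoids, Ma introduced a notion of pure infiniteness in \cite{Ma}. His main theorem (Theorem A there) says that $C^*_r(\CG)$ is purely infinite if $\CG$ is purely infinite, $C_0(\GU)$ separates ideals of $C^*_r(\CG)$, and all open sets in $\GU$ are \textit{groupoid small}. He verified the last hypothesis for essentially principal groupoids with finitely many invariant closed sets.

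In this paper, we study how much of this hypothesis is needed. Groupoid smallness forces $\CG$ to be strongly effective, a standard freeness condition satisfied by all essentially principal groupoids. Our first main result shows that nothing more is required unless the unit space contains a strongly infinite-dimensional compact set, such as the Hilbert cube. We call $\GU$ \textit{weakly infinite-dimensional} if it contains no such set (see Definition \ref{def:wid}). This covers all finite-dimensional spaces and all countable-dimensional metrizable spaces.

\begin{customthm}{A}(Theorem \ref{thm:main})
Let $\CG$ be a locally compact Hausdorff \'{e}tale strongly effective groupoid such that $C_0(\GU)$ separates ideals of $C^*_r(\CG)$.
\begin{enumerate}[label=(\roman*)]
\item If $\CG$ is purely infinite and $\GU$ is weakly infinite-dimensional, then $C^*_r(\CG)$ is strongly purely infinite.
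\item Suppose that every compact subset of $\GU$ has finite covering dimension, or that all open sets in $\GU$ are groupoid small. Then $C^*_r(\CG)$ is strongly purely infinite if and only if every non-zero function in $C_0(\GU)_+$ is properly infinite in $C^*_r(\CG)$.
\end{enumerate}
\end{customthm}

No assumption is made on the lattice of invariant sets or on the existence of projections, and the proof does not use \cite{OAI}. Part (ii) contains Ma's theorem, and it extends the characterizations in \cite{R-S} and \cite{B-L} from dimension zero to every finite dimension. Twisted and non-Hausdorff groupoids are discussed in Remark \ref{rmk:twist}. In the amenable case we obtain the following.

\begin{cor}\label{cor:Oinf}
Let $\CG$ be an amenable, second countable, essentially principal locally compact Hausdorff \'{e}tale groupoid with weakly infinite-dimensional unit space. If $\CG$ is purely infinite, then $C^*_r(\CG)\otimes\CO_\infty\simeq C^*_r(\CG)$.
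\end{cor}

One would like to have Theorem A(i) for arbitrary unit spaces. Our second main result shows that this is false, even for amenable principal groupoids.

\begin{customthm}{B}(Theorems \ref{thm:counter} and \ref{thm:compact})
There is a free action of $\Gamma=\bigoplus_\N\Z/2\Z$ on a second countable locally compact Hausdorff space $X$ such that the transformation groupoid is purely infinite while $C_0(X)\rtimes_r\Gamma$ is not even weakly purely infinite. There is also an amenable essentially free action of $\Gamma\ast\Gamma$ on a compact metrizable space with these two properties.
\end{customthm}

In both examples the functions on the space separate ideals and the non-zero positive ones are properly infinite. Therefore neither groupoid smallness in \cite{Ma} nor the uniform tower property in \cite{M2} can simply be deleted. The first example also bears on the local pure infiniteness of Blanchard and Kirchberg \cite{B-K}. This property follows from weak pure infiniteness, and the converse was left open there.

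\begin{cor}\label{cor:lpi}
There is a separable nuclear $C^*$-algebra which is locally purely infinite but not weakly purely infinite.
\end{cor}

Finally, we settle two problems on groupoids raised in \cite{Ma}. Corollary \ref{cor:small} shows that all open sets of units in an essentially principal ample groupoid are groupoid small. The following was conjectured in Section 5 of \cite{Ma} and proved there in the ample case.

\begin{customthm}{C}(Theorem \ref{thm:conj})
A locally compact Hausdorff \'{e}tale groupoid is purely infinite if and only if it is weakly purely infinite and has no global fixed unit.
\end{customthm}

The paper proceeds as follows. Section 2 collects definitions and known results. In Section 3, we introduce our main tool, the disjoint shrinking property, and compare it with groupoid smallness. In Section 4, we verify this property under assumptions on the dimension and prove Theorem C. Section 5 contains the proof of Theorem A, and Section 6 contains the examples.

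\section{Preliminaries}
Except in Remark \ref{rmk:twist}, $\CG$ denotes a locally compact Hausdorff \'{e}tale groupoid with source map $s$ and range map $r$. We do not assume second countability. For $B\subset\CG$ and $S\subset\GU$ we write
\[B\cdot S=r(BS)\quad\text{and}\quad [S]=r(\CG S).\]
Thus $[S]$ is the smallest invariant set containing $S$, it is open if $S$ is open, and $[u]$ is the orbit of a unit $u$. We write $S^\circ$ for the interior of $S$ and $\supp(f)$ for the open support of a function $f$. Two consequences of local compactness will be used throughout. First, if $O_1,\dots,O_n$ are open and $K\subset[\bigcup_iO_i]$ is compact, then there are compact sets $L_i\subset O_i$ with $K\subset[\bigcup_iL_i^\circ]$. Second, a compact subset of $\CG$ is covered by finitely many compact subsets of open bisections.

The following notions are taken from \cite{Ma}. For a compact $K$ and an open $V$ in $\GU$, we write $K\prec_\CG V$ if there are finitely many open bisections whose sources cover $K$ and whose ranges are pairwise disjoint subsets of $V$. For open sets $U,V$, we write $U\prec_\CG V$ if $K\prec_\CG V$ for all compact $K\subset U$. We write $U\prec_{\CG,2}V$ if for each compact $K\subset U$ there are disjoint non-empty open sets $V_1,V_2\subset V$ with $K\prec_\CG V_1$ and $K\prec_\CG V_2$.

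\begin{defn}
In the following, $U$ and $V$ range over the non-empty open sets in $\GU$.
\begin{enumerate}[label=(\roman*)]
\item $\CG$ is \textit{purely infinite} if $U\subset[V]$ implies $U\prec_{\CG,2}V$.
\item $\CG$ is \textit{weakly purely infinite} if $U\subset[V]$ implies $U\prec_\CG V$.
\item $\CG$ has \textit{paradoxical comparison} if $U\prec_{\CG,2}U$ for all $U$.
\item An open set $M\subset\GU$ is \textit{groupoid small} if for all compact sets $C\subset\CG\setminus\GU$ and $K\subset M$ there is an open set $O\subset M$ with $K\subset[O]$ and $OCO=\emptyset$.
\end{enumerate}
\end{defn}

The original form of (iv) also asks for a compact $F\subset O$ with $K\subset[F]$, which exists automatically. Pure infiniteness is equivalent to paradoxical comparison by \cite[Theorem 5.1]{Ma}. We say $\CG$ has \textit{perfect orbits} if the intersection of an orbit with an open set is always empty or infinite. A purely infinite groupoid has perfect orbits, because $[u]\cap U=\{u\}$ is incompatible with $U\prec_{\CG,2}U$.

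We say $\CG$ is \textit{strongly effective} if, for every closed invariant set $Y$, no non-empty open subset of $\CG|_Y\setminus Y$ consists of isotropy. This holds if $\CG$ is \textit{essentially principal}, i.e., if the units with trivial isotropy are dense in every closed invariant set. For group actions the latter condition is called essential freeness.

\begin{lem}\label{lem:effective}
The groupoid $\CG$ is strongly effective if and only if for every open $M\subset\GU$, $u\in M$ and compact $C\subset\CG\setminus\GU$ there is an open $U\subset M$ with $u\in[U]$ and $UCU=\emptyset$. In particular, if all open sets in $\GU$ are groupoid small, then $\CG$ is strongly effective.
\end{lem}
\begin{proof}
Suppose $\CG$ is strongly effective and let $Y$ be the closed invariant set $\overline{[u]}$. Cover $C$ by finitely many compact subsets $C_k$ of open bisections $B_k\subset\CG\setminus\GU$. The compact set $\{y\in Y: yC_ky\neq\emptyset\}$ contains no non-empty open subset $N$ of $Y$, since $B_kN$ would consist of isotropy. Hence the union of these sets is closed and nowhere dense in $Y$, and there is a $v\in[u]\cap M$ with $vCv=\emptyset$. As $(r,s)(C)$ is compact and misses $(v,v)$, a small neighborhood $U$ of $v$ works.

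If $\CG$ is not strongly effective, there are a closed invariant set $Y$ and a precompact open bisection $B\subset\CG\setminus\GU$ such that $BY$ is non-empty and consists of isotropy. Then the condition fails for $M=s(B)$, $C=\overline{B}$ and any $u\in M\cap Y$.
\end{proof}

We refer to \cite{E} for dimension theory.

\begin{defn}\label{def:wid}
A compact Hausdorff space $K$ is \textit{weakly infinite-dimensional} if for every sequence of open covers $\{U_n^1,U_n^2\}$ of $K$ there are open sets $V_n^i\subset U_n^i$ such that $V_n^1\cap V_n^2=\emptyset$ for all $n$ and $\bigcup_n(V_n^1\cup V_n^2)=K$. Otherwise it is \textit{strongly infinite-dimensional}. We call a locally compact Hausdorff space weakly infinite-dimensional if all its compact subsets are.
\end{defn}

On passing to complements, this is Alexandroff's condition that every sequence of pairs of disjoint closed sets admits partitions with empty intersection. It is satisfied by compact spaces of finite covering dimension, by countable-dimensional compact metrizable spaces, and by compact $C$-spaces. We will also use the classical fact that if $K$ is compact Hausdorff and $\dim K\leq d$, then the maps omitting $0$ are dense in $C(K,\R^{d+1})$.

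We write $\precsim$ for Cuntz subequivalence and $\sim$ for Cuntz equivalence. A non-zero positive element $b$ is \textit{properly infinite} if $b\oplus b\precsim b$. We need the following facts on positive elements $a,b$ of matrix algebras over a $C^*$-algebra $A$.
\begin{enumerate}[label=(C\arabic*)]
\item If $b$ is properly infinite or zero and $a$ lies in the ideal generated by $b$, then $a\precsim b$ (\cite[Proposition 3.5]{K-Rord}).
\item If $\epsilon>0$ and either $\|a-b\|<\epsilon$ or $a\precsim b$, then $(a-\epsilon)_+=y^*by$ for some matrix $y$ over $A$ (\cite[Lemma 2.2]{Kir-Rord}).
\end{enumerate}
The algebra $A$ is \textit{purely infinite} if every non-zero $b\in A_+$ is properly infinite. It is \textit{weakly purely infinite} if there is a $d$ such that $b^{\oplus d}$ is properly infinite for every non-zero $b\in A_+$. This should not be confused with the property of groupoids of the same name. It is \textit{strongly purely infinite} if for all $a_1,a_2\in A_+$, $c\in A$ and $\epsilon>0$ there are $s_1,s_2\in A$ with
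\begin{equation}\label{eq:spi}
\|s_1^*a_1s_1-a_1\|<\epsilon,\quad \|s_2^*a_2s_2-a_2\|<\epsilon\quad\text{and}\quad\|s_1^*cs_2\|<\epsilon.
\end{equation}
Strong pure infiniteness implies pure infiniteness, and for separable nuclear $A$ it is equivalent to $A\otimes\CO_\infty\simeq A$. See \cite[Section 3]{Kir-S} for this form of the definition and these facts.

Let $E:C^*_r(\CG)\to C_0(\GU)$ be the canonical conditional expectation and $\pi_u$ the regular representation on $\ell^2(\CG_u)$, where $\CG_u=s^{-1}(u)$. For every ideal $I$ of $C^*_r(\CG)$ one has $I\cap C_0(\GU)=C_0(Z)$ for an open invariant set $Z$. In particular, if $e,f\in C_0(\GU)$ and $\supp(f)\subset[\supp(e)]$, then $f$ lies in the ideal generated by $e$. We say $C_0(\GU)$ \textit{separates ideals} if $I$ is determined by $Z$. This holds when $\CG$ is amenable and essentially principal \cite{B-L}. Finally, if $\CG$ is purely infinite, then all non-zero functions in $C_0(\GU)_+$ are properly infinite in $C^*_r(\CG)$ by \cite[Proposition 6.3]{Ma}.

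\section{The disjoint shrinking property}
In this section, we study a property saying that the unit space behaves like a zero-dimensional space when covers are only required to meet every orbit.

\begin{defn}
We say $\CG$ has the \textit{disjoint shrinking property} if for all open sets $O_1,O_2\subset\GU$ and every compact set $K\subset[O_1\cup O_2]$ there are disjoint open sets $V_1\subset O_1$ and $V_2\subset O_2$, possibly empty, with $K\subset[V_1\cup V_2]$.
\end{defn}

It is equivalent to ask for disjoint compact sets instead of disjoint open sets. We first show that one can also keep prescribed translates apart.

\begin{lem}\label{lem:shrink}
Suppose $\CG$ has the disjoint shrinking property. Let $O_1,\dots,O_n\subset\GU$ be open and let $K\subset[\bigcup_iO_i]$ and $C\subset\CG$ be compact. Then there are open sets $V_i\subset O_i$ such that $K\subset[\bigcup_iV_i]$ and $V_iCV_j=\emptyset$ whenever $i\neq j$.
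\end{lem}
\begin{proof}
The relation $V_iCV_j=\emptyset$ survives further shrinking. So it suffices to treat one pair, say $(i,j)=(1,2)$, and a compact subset $C$ of an open bisection $B$. Put $O_2'=O_2\setminus s(C)$. Since $O_2\subset O_2'\cup[B\cdot O_2]$, the compact set
\[K'=K\setminus[O_2'\cup O_3\cup\dots\cup O_n]\]
lies in $[O_1\cup B\cdot O_2]$. Choose disjoint open sets $V_1\subset O_1$ and $V\subset B\cdot O_2$ with $K'\subset[V_1\cup V]$. Define $V_2=O_2'\cup B^{-1}\cdot V$ and $V_k=O_k$ for $k\geq3$. Then $K\subset[\bigcup_iV_i]$, and $C\cdot V_2\subset V$ is disjoint from $V_1$.
\end{proof}

\begin{lem}\label{lem:halve}
Suppose $\CG$ has the disjoint shrinking property and perfect orbits. Let $W\subset\GU$ be open and $K\subset[W]$ compact. Then there are disjoint open sets $W_1,W_2\subset W$ with $K\subset[W_1]\cap[W_2]$.
\end{lem}
\begin{proof}
Every orbit meeting $K$ has at least two points in $W$. Hence there are open bisections $B_1,\dots,B_n$, all contained in one compact set $C$, such that $s(B_i)$ and $r(B_i)$ are disjoint subsets of $W$ for each $i$ and $K\subset[\bigcup_is(B_i)]$. Apply Lemma \ref{lem:shrink} to $O_i=s(B_i)$ and put $W_1=\bigcup_iV_i$ and $W_2=\bigcup_jB_j\cdot V_j$. The set $V_i\cap B_j\cdot V_j$ is empty for $i\neq j$ by that lemma, and for $i=j$ by the choice of $B_i$. Moreover $K\subset[W_1]=[W_2]$.
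\end{proof}

The next result plays the role of the $G$-separating condition in \cite{Kir-S2}.

\begin{prop}\label{prop:separate}
Suppose $\CG$ has the disjoint shrinking property and perfect orbits. For $i=1,2$, let $O_i\subset\GU$ be open and $K_i\subset[O_i]$ compact. Then for every compact $C\subset\CG$ there are open sets $V_i\subset O_i$ such that $K_i\subset[V_i]$ for $i=1,2$ and $V_1CV_2=\emptyset$.
\end{prop}
\begin{proof}
We first prove the statement with $V_1\cap V_2=\emptyset$ in place of $V_1CV_2=\emptyset$. Choose compact sets $L_i\subset O_i$ with $K_i\subset[L_i^\circ]$. Since $L_1^\circ$ is the union of the open sets $L_1^\circ\setminus L_2$ and $L_1^\circ\cap O_2$, the disjoint shrinking property gives disjoint compact sets $P_1\subset L_1\setminus L_2$ and $Q_1\subset L_1\cap O_2$ with $K_1\subset[P_1^\circ\cup Q_1]$. Likewise there are disjoint compact sets $P_2\subset L_2\setminus L_1$ and $Q_2\subset L_2\cap O_1$ with $K_2\subset[P_2^\circ\cup Q_2]$. Then $P_1\cap P_2=\emptyset$, and the open set
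\[W=(O_1\cap O_2)\setminus(P_1\cup P_2)\]
contains $Q_1\cup Q_2$. Apply Lemma \ref{lem:halve} to $Q_1\cup Q_2$ and $W$. The sets $V_i=P_i^\circ\cup W_i$ are disjoint and satisfy $K_i\subset[V_i]$.

For the general statement we may again assume that $C$ lies in an open bisection $B$. Put $O_2'=O_2\setminus s(C)$. By the first part there are disjoint open sets $V_1\subset O_1$ and $V\subset B\cdot O_2$ with $K_1\subset[V_1]$ and $K_2\setminus[O_2']\subset[V]$. Then $V_1$ and $V_2=O_2'\cup B^{-1}\cdot V$ are as required.
\end{proof}

We can now split groupoid smallness into a freeness condition and a condition on covers.

\begin{prop}\label{prop:small}
If $\CG$ is strongly effective and has the disjoint shrinking property, then all open sets in $\GU$ are groupoid small. The converse holds if $\CG$ has perfect orbits.
\end{prop}
\begin{proof}
Let $M$ be open and let $K\subset M$ and $C\subset\CG\setminus\GU$ be compact. Lemma \ref{lem:effective} gives open sets $O_1,\dots,O_n\subset M$ with $K\subset[\bigcup_iO_i]$ and $O_iCO_i=\emptyset$. With $V_i$ as in Lemma \ref{lem:shrink}, the set $O=\bigcup_iV_i$ satisfies $K\subset[O]$ and $OCO=\emptyset$.

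For the converse, $\CG$ is strongly effective by Lemma \ref{lem:effective}. Let $O_1,O_2$ be open and $K\subset[O_1\cup O_2]$ compact. Choose compact sets $L_i\subset[O_i]$ such that $M=L_1^\circ\cup L_2^\circ$ contains $K$. Since $s$ is open, there is a compact set $\Omega_1\subset r^{-1}(O_1)$ with $L_1\subset s(\Omega_1)$. For $u\in L_2$ the set $\CG_u\cap r^{-1}(O_2)$ is infinite, whereas $\CG_u\cap\Omega_1$ is finite. So there is also a compact subset $\Omega_2$ of the open set $r^{-1}(O_2)\setminus\Omega_1$ with $L_2\subset s(\Omega_2)$. The compact set $C=\Omega_1^{-1}\Omega_2$ contains no unit. As $M$ is groupoid small, there is a compact $F\subset M$ with $K\subset[F]$ and $FCF=\emptyset$. Then the compact sets $\Omega_i\cdot F\subset O_i$ are disjoint, and $K\subset[F]=[\Omega_1\cdot F\cup\Omega_2\cdot F]$.
\end{proof}

\section{Pure infiniteness and the dimension of the unit space}
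In this section, we establish the disjoint shrinking property in three situations. We begin with the observation that a purely infinite groupoid has room for infinitely many copies of a compact set.

\begin{lem}\label{lem:copies}
Suppose $\CG$ is purely infinite. Let $O\subset\GU$ be open and $K\subset[O]$ non-empty and compact. Then there are pairwise disjoint open sets $W_1,W_2,\ldots\subset O$ with $K\prec_\CG W_n$ for all $n$.
\end{lem}
\begin{proof}
Since $[O]\prec_{\CG,2}O$, there are disjoint open sets $W_1,O'\subset O$ with $K\prec_\CG W_1$ and $K\prec_\CG O'$. Then $K\subset[O']$, so the argument can be repeated in $O'$.
\end{proof}

The proof of (ii) below is a general position argument of the kind used for small boundaries and markers of finite-dimensional systems in \cite{Li}, \cite{Gu} and \cite{Sz}.

\begin{thm}\label{thm:dsp}
Each of the following conditions implies that $\CG$ has the disjoint shrinking property.
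\begin{enumerate}[label=(\roman*)]
\item $\CG$ is purely infinite and $\GU$ is weakly infinite-dimensional.
\item $\CG$ has perfect orbits and every compact subset of $\GU$ has finite covering dimension.
\item Every open invariant set is a union of open sets of the form $[L]$ with $L$ compact.
\end{enumerate}
\end{thm}
\begin{proof}
Let $O_1,O_2$ be open and let $K\subset[O_1\cup O_2]$ be non-empty and compact.

(i). Lemma \ref{lem:copies} gives finite families $\mathcal B_1,\mathcal B_2,\dots$ of open bisections such that the sources in each family cover $K$, and all the ranges, taken over all the families, are pairwise disjoint subsets of $O_1\cup O_2$. For each $n$ the two sets
\[U_n^i=K\cap\bigcup_{B\in\mathcal B_n}B^{-1}\cdot O_i\qquad(i=1,2)\]
form an open cover of $K$. Apply Definition \ref{def:wid}, pass to a finite subcover and shrink it to a closed cover. This gives compact sets $D_n^i\subset U_n^i$, for $n\leq m$ and $i=1,2$, which cover $K$ and satisfy $D_n^1\cap D_n^2=\emptyset$. Choose disjoint open neighborhoods $N_n^1,N_n^2$ of $D_n^1,D_n^2$ in $\GU$ and define
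\[V_i=O_i\cap\bigcup_{n\leq m}\bigcup_{B\in\mathcal B_n}B\cdot N_n^i.\]
All the sets $B\cdot N_n^i$ occurring here are pairwise disjoint, so $V_1\cap V_2=\emptyset$. If $u\in D_n^i$, then some $B\in\mathcal B_n$ moves $u$ into $O_i$ and thus into $V_i$. Hence $K\subset[V_1\cup V_2]$.

(ii). Choose a compact $L\subset O_1\cup O_2$ with $K\subset[L^\circ]$. For a compact set $Z\subset K$ put
\[\CH(Z)=\big\{h\in C(L,\R): Z\subset[\{u\in L^\circ: h(u)\neq0\}]\big\}.\]
If $h\in\CH(Z)$, then $Z\subset[\{u\in L^\circ:|h(u)|>\epsilon\}]$ for some $\epsilon>0$. Therefore $\CH(Z)$ is open in the uniform norm. Let $d=\dim K$. As orbits are perfect, each point of $K$ has a compact neighborhood $Z$ in $K$ for which there are open bisections $B_0,\dots,B_d$ with $Z\subset s(B_k)$ and with pairwise disjoint ranges in $L^\circ$. Given $h\in C(L,\R)$, the map
\[Z\to\R^{d+1},\qquad z\mapsto(h(B_0\cdot z),\dots,h(B_d\cdot z))\]
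has arbitrarily small perturbations that omit $0$. Since the compact sets $B_k\cdot Z$ are disjoint, Tietze's theorem shows that these come from equally small perturbations of $h$. Thus $\CH(Z)$ is dense. Finitely many such sets $Z$ cover $K$, so $\CH(K)$ is a finite intersection of dense open sets and is dense.

Now choose $h_0\in C(L,\R)$ equal to $1$ on $L\setminus O_2$ and to $-1$ on $L\setminus O_1$, and choose $h\in\CH(K)$ with $\|h-h_0\|<1$. The sets $V_1=\{u\in L^\circ:h(u)>0\}$ and $V_2=\{u\in L^\circ:h(u)<0\}$ are as required.

(iii). By compactness there is an open set $Z=[L]$, with $L$ compact, such that $K\setminus[O_2]\subset Z\subset[O_1]$. Since $[O_1\cap Z]=Z$, there is a compact $F_1\subset O_1\cap Z$ with $L\subset[F_1]$, and so $[F_1]=Z$. Choose a compact $F\subset O_2$ with $K\setminus Z\subset[F]$ and put $F_2=F\setminus Z$. Then $F_1$ and $F_2$ are disjoint compact sets with $K\subset[F_1\cup F_2]$.
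\end{proof}

Condition (iii) holds if $\CG$ is ample and, more generally, if compact open sets separate the open invariant sets. It also holds if there are only finitely many open invariant sets, because then each of them equals $[L^\circ]$ for one of its compact subsets $L$. Proposition \ref{prop:small} therefore gives the following extension of \cite[Proposition 6.9]{Ma}, which answers the question raised after Theorem 6.8 there.

\begin{cor}\label{cor:small}
If $\CG$ is strongly effective and satisfies one of the conditions of Theorem \ref{thm:dsp}, then all open sets in $\GU$ are groupoid small. In particular, this holds for all essentially principal ample groupoids.
\end{cor}

We close this section with Theorem C, which needs no assumption on the dimension. A \textit{global fixed unit} is a unit whose orbit is a single point. We use the groupoid semigroup $\CW(\CG)$ of \cite[Section 4]{Ma}. It is a positively ordered commutative monoid in which every open set $U\subset\GU$ has a class $\langle U\rangle$. One has $\langle U\cup V\rangle\leq\langle U\rangle+\langle V\rangle$, with equality for disjoint sets. For non-empty $U$ and $V$, the relations $\langle U\rangle\leq\langle V\rangle$ and $2\langle U\rangle\leq\langle V\rangle$ mean $U\prec_\CG V$ and $U\prec_{\CG,2}V$, respectively. The proof imitates the use in \cite{K-Rord} of the ideal of elements absorbed by a given positive element.

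\begin{thm}\label{thm:conj}
The groupoid $\CG$ is purely infinite if and only if it is weakly purely infinite and has no global fixed unit.
\end{thm}
\begin{proof}
A purely infinite groupoid is weakly purely infinite and has perfect orbits, so only the ``if'' part needs proof. Let $U$ be open, let $K\subset U$ be non-empty and compact, and put $Z=[U]$. For $u\in K$, choose an open bisection $B$ with $u\in s(B)\subset U$ and $s(B)\cap r(B)=\emptyset$, and an open neighborhood $N$ of $u$ with $\overline{N}\subset s(B)$. Then $B$ moves $\overline N$ into $Z\setminus\overline N$, so $[Z\setminus\overline N]=Z$. Weak pure infiniteness gives
\[\langle Z\rangle+\langle N\rangle\leq\langle Z\setminus\overline N\rangle+\langle N\rangle\leq\langle Z\rangle.\]
Cover $K$ by finitely many such sets $N_1,\dots,N_n$. Applying this inequality $2n$ times, and then using $Z\prec_\CG U$, one obtains
\[2\Big\langle\bigcup_kN_k\Big\rangle\leq\langle Z\rangle+2\sum_k\langle N_k\rangle\leq\langle Z\rangle\leq\langle U\rangle.\]
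Since $K$ is arbitrary, $U\prec_{\CG,2}U$. Thus $\CG$ has paradoxical comparison and is purely infinite.
\end{proof}

\section{Strong pure infiniteness of reduced groupoid $C^*$-algebras}
In this section, we pass from functions on the unit space to arbitrary positive elements. We write $A=C^*_r(\CG)$ and begin with two standard observations.

\begin{lem}\label{lem:standard}
\begin{enumerate}[label=(\roman*)]
\item If $C_0(\GU)$ separates ideals of $A$, then every $a\in A_+$ lies in the ideal generated by $E(a)$.
\item If all non-zero functions in $C_0(\GU)_+$ are properly infinite in $A$, then $\CG$ has perfect orbits.
\end{enumerate}
\end{lem}
\begin{proof}
(i). Let $I$ be the ideal generated by $E(a)$ and write $I\cap C_0(\GU)=C_0(Z)$. The ideal $\bigcap_{u\notin Z}\ker\pi_u$ has the same intersection with $C_0(\GU)$, so it equals $I$. For $u\notin Z$, the diagonal entries of the positive operator $\pi_u(a)$ are the values of $E(a)$ on $[u]$, which vanish. Hence $\pi_u(a)=0$, and $a\in I$.

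(ii). Otherwise $[u]\cap U=\{u\}$ for some unit $u$ and open set $U$. Choose $f\in C_c(U)_+$ with $f(u)=1$. Then $p=\pi_u(f)$ is the projection onto $\ell^2(\CG_u^u)$, where $\CG_u^u$ is the isotropy group, and $p\pi_u(A)p\simeq C^*_r(\CG_u^u)$ has a tracial state. So $p$ is not properly infinite in $\pi_u(A)$, and therefore $f$ is not properly infinite in $A$.
\end{proof}

\begin{prop}\label{prop:spi}
Suppose $\CG$ is strongly effective and has the disjoint shrinking property, and $C_0(\GU)$ separates ideals of $A$. If all non-zero functions in $C_0(\GU)_+$ are properly infinite in $A$, then $A$ is strongly purely infinite.
\end{prop}
\begin{proof}
Let $a_1,a_2\in A_+$, $c\in A$ and $\epsilon>0$. Lemma \ref{lem:standard}(i) and (C1) give $a_i\precsim E(a_i)$. So there are $\delta>0$ and $d_1,d_2\in A$ such that the functions $f_i=(E(a_i)-2\delta)_+$ satisfy $\|d_i^*f_id_i-a_i\|<\epsilon/2$. Let $R$ be larger than $\|d_i\|^2$ and $\|f_i\|+1$ for $i=1,2$, and choose $0<\eta<1$ with
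\[2R^2\eta/\delta+R\eta<\epsilon/2.\]
Choose $b_1,b_2,b_3\in C_c(\CG)$ within $\eta$ of $a_1,a_2,c$, respectively, and a compact set $C\subset\CG$ containing their supports. The compact set $K_i=\{E(a_i)\geq2\delta\}$ lies in the open set $O_i=\{E(a_i)>\delta\}$, and $\CG$ has perfect orbits by Lemma \ref{lem:standard}(ii). Applying first Proposition \ref{prop:small} and then Proposition \ref{prop:separate}, we obtain open sets $V_i\subset O_i$ with
\[K_i\subset[V_i],\qquad V_i(C\setminus\GU)V_i=\emptyset\qquad\text{and}\qquad V_1CV_2=\emptyset.\]

Choose $e_i\in C_c(V_i)_+$ with $K_i\subset[\supp(e_i)]$. Then $f_i$ lies in the ideal generated by $e_i$, so $f_i\precsim e_i$ by (C1). Hence there is a $t_i\in e_i^{1/2}A$ with $\|t_i^*t_i-f_i\|<\eta$, and in particular $\|t_i\|^2\leq R$. Next choose $g_i\in C_c(V_i)$ such that $0\leq g_i\leq\delta^{-1/2}$ and $g_i^2E(a_i)=1$ on $\supp(e_i)$. Then $g_i^2E(a_i)t_i=t_i$. By the choice of the sets $V_i$, one has $g_ib_ig_i=g_i^2E(b_i)$ and $g_1b_3g_2=0$. Therefore
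\[\|g_ia_ig_i-g_i^2E(a_i)\|\leq2\eta/\delta\qquad\text{and}\qquad\|g_1cg_2\|\leq\eta/\delta.\]
For $s_i=g_it_id_i$ this yields
\[\|s_i^*a_is_i-d_i^*f_id_i\|\leq2R^2\eta/\delta+R\eta<\epsilon/2\qquad\text{and}\qquad\|s_1^*cs_2\|\leq R^2\eta/\delta<\epsilon.\]
Thus \eqref{eq:spi} holds.
\end{proof}

\begin{thm}\label{thm:main}
Let $\CG$ be strongly effective and suppose that $C_0(\GU)$ separates ideals of $C^*_r(\CG)$.
\begin{enumerate}[label=(\roman*)]
\item If $\CG$ is purely infinite and $\GU$ is weakly infinite-dimensional, then $C^*_r(\CG)$ is strongly purely infinite.
\item Suppose that every compact subset of $\GU$ has finite covering dimension, or that all open sets in $\GU$ are groupoid small. Then $C^*_r(\CG)$ is strongly purely infinite if and only if every non-zero function in $C_0(\GU)_+$ is properly infinite in $C^*_r(\CG)$.
\end{enumerate}
\end{thm}
\begin{proof}
Part (i) follows from \cite[Proposition 6.3]{Ma}, Theorem \ref{thm:dsp}(i) and Proposition \ref{prop:spi}. In (ii), the ``only if'' part is clear. For the other direction, $\CG$ has perfect orbits by Lemma \ref{lem:standard}(ii). So it has the disjoint shrinking property, by Theorem \ref{thm:dsp}(ii) or Proposition \ref{prop:small}, and Proposition \ref{prop:spi} applies.
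\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Oinf}]
Here $\CG$ is strongly effective, $C_0(\GU)$ separates ideals, and $C^*_r(\CG)$ is separable and nuclear. Now apply Theorem \ref{thm:main}(i).
\end{proof}

\begin{rmk}\label{rmk:twist}
The argument also applies in the setting of \cite{K-M} and \cite{K-M-P}. Let $(\CG,\mathcal L)$ be a twisted, possibly non-Hausdorff, \'{e}tale groupoid with locally compact Hausdorff unit space, which is residually topologically free and essentially exact. By \cite[Theorem 1]{K-M}, the algebra $A=C^*_{\mathrm{ess}}(\CG,\mathcal L)$ is strongly purely infinite as soon as \eqref{eq:spi} can be solved for all $a_1,a_2\in C_0(\GU)_+$ and $c\in A$. For such $a_i$, the proof of Proposition \ref{prop:spi} needs neither $E$ nor $b_1,b_2$. It only needs Proposition \ref{prop:separate} and the identity $g_1b_3g_2=0$, where $b_3$ is now a finite sum of compactly supported sections over bisections. The proofs of Proposition \ref{prop:separate} and Theorem \ref{thm:dsp} use the Hausdorff property only for $\GU$. Hence $A$ is strongly purely infinite if $\CG$ has perfect orbits, one of the conditions of Theorem \ref{thm:dsp} holds, and all non-zero functions in $C_0(\GU)_+$ are properly infinite in $A$.
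\end{rmk}

\section{Purely infinite groupoids whose $C^*$-algebras are not purely infinite}
In this section, we prove Theorem B. As in R{\o}rdam's purely infinite AH-algebra \cite{Ro}, infiniteness will appear in a limit of matrix algebras over non-compact spaces. As in Villadsen's construction \cite{V}, the connecting maps are given by coordinate projections and an Euler class obstructs comparison. To have both features at once, we give each coordinate one extra real parameter and spend these parameters on equations that force paradoxical decompositions.

Fix $d\geq1$. Let $P=\C\mathrm P^d$ and let $q\in C(P,M_{d+1})$ be the rank one projection whose range is the tautological line bundle $\xi$. The Euler class $e(\xi^{\oplus d})=c_1(\xi)^d$ generates $H^{2d}(P;\Z)$. Let $Q=(P\times[0,1])/(P\times\{0\})$ be the cone over $P$, with vertex $\ast$ and height function $\ell:Q\to[0,1]$. We regard $q$ and $\xi$ as defined on $Q\setminus\{\ast\}=P\times(0,1]$.

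Define finite groups by $F_0=\{0\}$ and $F_j=F_{j-1}\oplus\Gamma_j$, where $\Gamma_j$ is a direct sum of copies of $\Z/2\Z$ with $|\Gamma_j|=4|F_{j-1}|$. Their union is $\Gamma=\bigoplus_\N\Z/2\Z$. Put $Q_j=Q^{F_j}$, denote the point $(\ast,\dots,\ast)$ by $\ast$ as well, and put $\ell_j(x)=\max_{v\in F_j}\ell(x(v))$. For $x\in Q_j$ and $i\in\Gamma_j$, define $x_i\in Q_{j-1}$ by $x_i(v)=x(v,i)$.

The construction depends on a sequence of continuous functions $H_j:Q_{j-1}\to[0,1]$, for $j\geq1$, each vanishing exactly at $\ast$. Given these, put $T_0=Q\setminus\{\ast\}$ and
\begin{equation}\label{eq:T}
T_j=\big\{x\in Q_j: x_i\in T_{j-1}\text{ for all }i,\text{ and }H_j(x_i)=\tfrac12H_j(x_0)\text{ for all }i\neq0\big\}.
\end{equation}
If $x\in Q_j$ satisfies the equations in \eqref{eq:T} and one $x_i$ equals $\ast$, then $x=\ast$. It follows by induction that $T_j\cup\{\ast\}$ is closed in $Q_j$ and that each map $x\mapsto x_i$ from $T_j$ to $T_{j-1}$ is proper.

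Let $F_j$ act on $X_j=T_j\times F_j$ by translation in the second coordinate. The map
\[X_j\to X_{j-1},\qquad(x,(v,i))\mapsto(x_i,v)\]
is proper and $F_{j-1}$-equivariant, though not necessarily surjective. The composite $X_j\to X_0=T_0$ is $(x,v)\mapsto x(v)$. The inverse limit $X^{(d)}=\varprojlim X_j$ is a second countable locally compact Hausdorff space, and the projections $p_j:X^{(d)}\to X_j$ are proper. An element of $F_k$ acts compatibly on all $X_j$ with $j\geq k$. This defines a free action of $\Gamma$ on $X^{(d)}$ for which $p_j$ is $F_j$-equivariant. Lemma \ref{lem:notcompare} will show in particular that $X^{(d)}$ is non-empty.

\begin{lem}\label{lem:paradox}
The functions $H_j$ can be chosen so that $\Gamma\curvearrowright X^{(d)}$ has paradoxical comparison.
\end{lem}
\begin{proof}
Suppose $X_{j-1}$ has been defined, and let $K\subset W\subset X_{j-1}$ with $K$ compact and $W$ open. We first describe a choice of $H_j$ that takes care of this one pair. Let $K'\subset W'$ be the projections of $K$ and $W$ to $T_{j-1}$. Choose a continuous $h:Q_{j-1}\to[0,1]$ equal to $1$ on $K'$ and to $0$ on the closed set $(T_{j-1}\cup\{\ast\})\setminus W'$, and define
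\[H_j=\max\{h,\ell_{j-1}/4\}.\]
Let $\tilde K$ and $\tilde W$ be the preimages of $K$ and $W$ in $X_j$. If $(x,(v,i))\in\tilde K$, then $H_j(x_i)=1$. By \eqref{eq:T} this forces $i=0$, and for every $i'\neq0$ one has $H_j(x_{i'})=1/2$ and thus $x_{i'}\in W'$. Fix an injection $\iota:\{1,2\}\times F_{j-1}\to\Gamma_j\setminus\{0\}$. For each $l\in\{1,2\}$, it follows that the open sets
\[U^l_{v,w}=\{(x,(v,0))\in X_j:(x_{\iota(l,v)},w)\in W\}\qquad(v,w\in F_{j-1})\]
cover $\tilde K$. The element $(w-v,\iota(l,v))$ of $F_j$ moves $U^l_{v,w}$ into
\[\tilde W\cap\big(T_j\times\{(w,\iota(l,v))\}\big),\]
and these sets are disjoint for distinct triples $(l,v,w)$. So there are disjoint open sets $V_1,V_2\subset\tilde W$ with $\tilde K\prec V_1$ and $\tilde K\prec V_2$ for the action of $F_j$.

Now fix a bijection $j\mapsto(k(j),n(j))$ from $\{1,2,\dots\}$ onto $\{0,1,\dots\}^2$ with $k(j)<j$. As soon as $X_k$ is defined, fix a countable base of precompact open sets for it, and list in a sequence all pairs $(\overline U,W)$ in which $U,W$ are finite unions of basic sets and $\overline U\subset W$. Choose $H_j$ as above for the preimage in $X_{j-1}$ of the $n(j)$-th pair of $X_{k(j)}$.

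Let $K$ be a non-empty compact subset of an open set $W\subset X^{(d)}$. There are a $k$ and an open set $O\subset X_k$ with $K\subset p_k^{-1}(O)\subset W$. Some listed pair $(K_0,W_0)$ satisfies $p_k(K)\subset K_0\subset W_0\subset O$, and it is treated at some step $j$. Pulling back by $p_j$ gives disjoint open sets $V_1,V_2\subset W$ with $K\prec V_1$ and $K\prec V_2$.
\end{proof}

The next lemma shows that the equations in \eqref{eq:T} never destroy the Euler class obstruction, whatever the functions $H_j$ are. Put $S_j=\{x\in T_j:\ell_j(x)=1\}$, and let $\xi_j$ be the vector bundle over $S_j$ whose fiber at $x$ is $\bigoplus_{v\in F_j}\xi_{x(v)}^{\oplus d}$.

\begin{lem}\label{lem:euler}
For each $j\geq0$, every continuous section of $\xi_j$ vanishes at some point of $S_j$.
\end{lem}
\begin{proof}
We first encode all the equations in one map $\mu_j:Q_j\to[0,\infty)^{F_j}$. Put $\mu_0=\ell$. With $c_0=1$ and $c_i=2$ for $i\neq0$, define
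\[\mu_j(x)(v,i)=c_iH_j(x_i)\frac{\mu_{j-1}(x_i)(v)}{\|\mu_{j-1}(x_i)\|_1}\quad\text{if }x_i\neq\ast,\]
and $\mu_j(x)(v,i)=0$ if $x_i=\ast$. Since $H_j$ vanishes exactly at $\ast$, induction shows that $\mu_j$ is well defined and continuous and has the following properties.
\begin{enumerate}[label=(\alph*)]
\item For $v\in F_j$, one has $\mu_j(x)(v)=0$ if and only if $x(v)=\ast$.
\item If $\mu_j(x)$ is a non-zero constant vector, then $x\in T_j$.
\end{enumerate}
Indeed, in (b) each $\mu_{j-1}(x_i)$ is a non-zero constant vector, so $x_i\in T_{j-1}$, and summing over $v$ shows that $c_iH_j(x_i)$ does not depend on $i$.

Let $\Delta$ be the simplex of probability vectors on $F_j$ and $\beta$ its barycenter. Put $M=P^{F_j}\times\Delta$ and $\partial M=P^{F_j}\times\partial\Delta$. Define $\psi:M\to Q_j$ by letting $\psi(p,t)(v)$ be the point of $Q$ represented by $(p(v),t(v)/\|t\|_\infty)$, so that $\ell_j\circ\psi=1$. Define
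\[\Phi:M\to\Delta,\qquad\Phi(m)=\frac{\mu_j(\psi(m))}{\|\mu_j(\psi(m))\|_1}.\]
By (a), the vectors $\Phi(p,t)$ and $t$ have the same zero coordinates. So the linear homotopy shows that $\Phi$ is homotopic to the second projection as a map of pairs $(M,\partial M)\to(\Delta,\partial\Delta)$. The compact set $Z=\Phi^{-1}(\beta)$ is disjoint from $\partial M$, and $\psi(Z)\subset S_j$ by (b).

Let $\Xi$ be the bundle over $M$ with fiber $\bigoplus_v\xi_{p(v)}^{\oplus d}$ at $(p,t)$, and let $\omega$ be a generator of $H^{|F_j|-1}(\Delta,\partial\Delta)$. By the K\"{u}nneth theorem,
\begin{equation}\label{eq:cup}
e(\Xi)\smile\Phi^*\omega=e(\xi^{\oplus d})\times\dots\times e(\xi^{\oplus d})\times\omega\neq0\quad\text{in }H^*(M,\partial M).
\end{equation}
Suppose that $\xi_j$ has a section without zeros. Its pullback under $\psi$ is a section of $\Xi|_Z$ without zeros, which extends to such a section over an open neighborhood $U$ of $Z$. Then $e(\Xi)$ vanishes on $U$ and so lifts to $H^*(M,U)$. On the other hand, $\omega$ lifts to $H^*(\Delta,\Delta\setminus\{\beta\})$, so $\Phi^*\omega$ lifts to $H^*(M,M\setminus Z)$. The cup product of the two lifts lies in $H^*(M,U\cup(M\setminus Z))=H^*(M,M)=0$. This contradicts \eqref{eq:cup}.
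\end{proof}

Write $A^{(d)}=C_0(X^{(d)})\rtimes_r\Gamma$. Since $C_0(X^{(d)})=\varinjlim C_0(X_j)$ and $\Gamma=\bigcup_jF_j$ is amenable, the universal property of crossed products gives
\[A^{(d)}=\varinjlim A_j,\qquad\text{where }A_j=C_0(X_j)\rtimes F_j\simeq C_0(T_j,M_{|F_j|}).\]
The image in $A_j$ of a function $g\in A_0=C_0(T_0)$ is $x\mapsto\operatorname{diag}(g(x(v)))_{v\in F_j}$. Define
\[f=(\ell-\tfrac12)_+\in A_0\qquad\text{and}\qquad a=fq\in M_{d+1}(A_0).\]
We use the letters $\ell$, $f$ and $a$ also for the images of these elements over $A_j$ and $A^{(d)}$.

\begin{lem}\label{lem:notcompare}
The relation $f\precsim a^{\oplus d}$ fails in $A^{(d)}$. In particular, $f\neq0$ in $A^{(d)}$.
\end{lem}
\begin{proof}
Otherwise there are a $j$ and a column $w$ over $A_j$ such that $\|w^*a^{\oplus d}w-f\|<1/4$ in $A_j$. For $x\in S_j$ the vector
\[\zeta(x)=\big((\ell(x(v))-\tfrac34)_+\big)_{v\in F_j}\in\C^{F_j}\]
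is non-zero and satisfies $\langle f(x)\zeta(x),\zeta(x)\rangle\geq\|\zeta(x)\|^2/4$. Hence $a^{\oplus d}(x)w(x)\zeta(x)\neq0$. After a fixed permutation of coordinates, the range of $a^{\oplus d}(x)$ is contained in the fiber of $\xi_j$ at $x$. So we have found a continuous section of $\xi_j$ without zeros, contrary to Lemma \ref{lem:euler}.
\end{proof}

\begin{thm}\label{thm:counter}
There is a free action of $\Gamma=\bigoplus_\N\Z/2\Z$ on a second countable locally compact Hausdorff space $X$ such that the transformation groupoid is purely infinite and $C_0(X)\rtimes_r\Gamma$ is not weakly purely infinite.
\end{thm}
\begin{proof}
For each $d$ choose the functions $H_j$ as in Lemma \ref{lem:paradox}. Then $\ell$ is properly infinite in $A^{(d)}$, so $\ell q\leq\ell^{\oplus(d+1)}\precsim\ell$. By (C2), one has $a=(\ell q-\frac12)_+=z^*z$ for a row $z=(z_1,\dots,z_{d+1})$ over $A^{(d)}$. The element $b_d=zz^*=\sum_kz_kz_k^*$ of $A^{(d)}$ satisfies $b_d\sim a$. Since $q$ has trace one, $f=\sum_kz_k^*z_k$ lies in the ideal generated by $b_d$. In particular $b_d\neq0$. If $b_d^{\oplus d}$ were properly infinite, then (C1) would give $f\precsim b_d^{\oplus d}\sim a^{\oplus d}$, contrary to Lemma \ref{lem:notcompare}.

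Let $X=\bigsqcup_{d\geq1}X^{(d)}$. The action of $\Gamma$ on $X$ is free. It has paradoxical comparison, because a compact set meets only finitely many of the summands, and so its groupoid is purely infinite. The elements $b_d$ show that $C_0(X)\rtimes_r\Gamma=\bigoplus_dA^{(d)}$ is not weakly purely infinite.
\end{proof}

By Theorem \ref{thm:main}(i), each $X^{(d)}$ contains a strongly infinite-dimensional compact set. We next turn the example into one on a compact space.

\begin{thm}\label{thm:compact}
There is an amenable essentially free action of $\Lambda=\Gamma\ast\Gamma$ on a compact metrizable space $X'$ such that the transformation groupoid is purely infinite and $C(X')\rtimes_r\Lambda$ is not weakly purely infinite.
\end{thm}
\begin{proof}
Let $Z$ be the set of vertices and ends of the Bass--Serre tree of $\Lambda$. Each edge cuts $Z$ into two halves, and the halves generate a compact metrizable topology. The action of $\Lambda$ on $Z$ is amenable because the vertex stabilizers are amenable (see \cite[Section 5.2]{B-O}). Let $Z=Z_1\sqcup Z_2$ be the halves of one edge. All vertices have infinite degree and $\Lambda$ is transitive on edges, so every non-empty open set $U\subset Z$ contains four pairwise disjoint sets, two translates of $Z_1$ and two of $Z_2$. Hence $Z$ has no isolated points, the action is minimal, and $Z$ is subequivalent to each of two disjoint open subsets of $U$. An element fixing $U$ pointwise fixes an edge and is therefore trivial. By Baire's theorem the points with trivial stabilizer are dense in $Z$.

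Regard $\Gamma$ as the first free factor, which is the stabilizer of a vertex $z_0$. With $X$ as in Theorem \ref{thm:counter}, let $Y=\Lambda\times_\Gamma X$ be the induced free $\Lambda$-space. It is the disjoint union of the open sets $gX$ for $g\Gamma\in\Lambda/\Gamma$. Let $\rho:Y\to Z$ send $gX$ to $gz_0$. Inside the product of $Z$ and the one-point compactification of $Y$, consider the closed invariant set
\[X'=\{(\rho(y),y):y\in Y\}\cup(Z\times\{\infty\}).\]
Thus $X'=Y\sqcup Z$ with $Y$ open, and the first projection $\bar\rho:X'\to Z$ is equivariant. In particular the action on $X'$ is amenable. A closed invariant set either contains $Z$ or misses it, so the action is essentially free.

To check paradoxical comparison, let $W\subset X'$ be non-empty and open. If $W\subset Y$, we apply Theorem \ref{thm:counter} in each $gX$. Otherwise $W$ contains $\bar\rho^{-1}(U)\setminus L$ for a non-empty open $U\subset Z$ and a compact $L\subset Y$. Since $\rho(L)$ is finite, $U'=U\setminus\rho(L)$ is non-empty and open, and $\bar\rho^{-1}(U')\subset W$. Pulling back from $Z$, we see that all of $X'$ is subequivalent to each of two disjoint open subsets of $W$.

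Finally, the reduction of the transformation groupoid to the open set $X$ is that of $\Gamma\curvearrowright X$. So $C_0(X)\rtimes_r\Gamma$ is a hereditary subalgebra of $C(X')\rtimes_r\Lambda$. Cuntz comparison in a hereditary subalgebra agrees with that in the whole algebra, so none of the elements $b_d^{\oplus d}$ is properly infinite in $C(X')\rtimes_r\Lambda$.
\end{proof}

Following \cite{B-K}, a $C^*$-algebra $A$ is \textit{locally purely infinite} if for every primitive ideal $J$ and every $b\in A_+\setminus J$ the algebra $\overline{bAb}$ has a stable $C^*$-subalgebra that is not contained in $J$.

\begin{proof}[Proof of Corollary \ref{cor:lpi}]
The algebra $A=C_0(X)\rtimes_r\Gamma$ of Theorem \ref{thm:counter} is separable and nuclear, so it remains to show that it is locally purely infinite. Let $J$ and $b$ be as above and write $J\cap C_0(X)=C_0(Z)$. By Lemma \ref{lem:standard}(i) there is a $u\notin Z$ with $E(b)(u)>0$, and we may assume $E(b)(u)=1$. Approximating $b$ by a finite sum and using freeness, we find $g\in C_c(X)$ with $0\leq g\leq1$, $g(u)=1$ and $\|gbg-g^2\|<1/2$. By (C2), the function $e=(g^2-\frac12)_+$ equals $y^*y$ for some $y\in b^{1/2}A$. The polar decomposition of $y$ gives an embedding of $\overline{eAe}$ into $\overline{bAb}$ which preserves the ideal generated by each element. So it suffices to find the stable subalgebra in $\overline{eAe}$.

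Apply Lemma \ref{lem:copies} to $K=\{e\geq1/4\}$ and $O=\supp(e)$, and choose $e_n\in C_c(W_n)_+$ with $K\subset[\supp(e_n)]$. Then $(e-\frac14)_+\precsim e_n$ by (C1). By (C2) there are $z_n\in e_n^{1/2}A$ with $z_n^*z_n=e'$, where $e'=(e-\frac38)_+$. Since $z_n^*z_m=0$ for $n\neq m$, the elements $z_nz_m^*$ of $\overline{eAe}$ generate a copy of $C^*(e')\otimes\mathcal K$. It is not contained in $J$ because $e'(u)>0$.
\end{proof}

We end with two questions that our methods leave open.

\begin{ques}
Let $\CG$ be purely infinite and suppose that $C_0(\GU)$ separates ideals of $C^*_r(\CG)$.
\begin{enumerate}[label=(\roman*)]
\item If $\CG$ is amenable and $C^*_r(\CG)$ is purely infinite, must $\CG$ have the disjoint shrinking property?
\item If $\GU$ is finite-dimensional but $\CG$ is not strongly effective, must $C^*_r(\CG)$ be purely infinite?
\end{enumerate}
\end{ques}

\end{document}
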